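\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,upgreek}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Proj}{\mathsf{\Pi}}
\newcommand{\ii}{\mathrm{i}}
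\newcommand{\bz}{\mathbf{z}}
\newcommand{\cs}{c_{\mathrm{s}}}
\newcommand{\gs}{\gamma_{\mathrm{s}}}

\begin{document}
\title[The Sobolev threshold for conformal viscous hydrodynamics]{The Sobolev threshold for first-order conformal causal relativistic viscous hydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate the Sobolev exponent at which the Cauchy problem for the conformal viscous fluid of Bemfica, Disconzi, and Noronha stops being well-posed. It is $r_*=(1+\sqrt{57})/4=2.137\ldots$ For $r>r_*$ we prove local well-posedness in $H^r\times H^{r-1}$ for large data, including continuous dependence. For $2<r<r_*$ we prove norm inflation near every state of rest, provided that the fastest characteristic speed is less than the speed of light. In particular, the Smith--Tataru theorem for quasilinear wave equations does not extend to this system.

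\bigskip
\noindent\textbf{Keywords:} relativistic viscous fluids; low regularity; Strichartz estimates; multiple speeds; norm inflation.

\bigskip
\noindent\textbf{Mathematics Subject Classification (2020):} Primary: 35Q75; Secondary: 35L72, 35B30, 35Q35.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Viscosity enters the description of the quark-gluon plasma and of neutron star mergers, and causal first-order models of it now have a substantial mathematical theory (see the survey \cite{DisReview}). In this paper we ask how rough the initial data can be for the simplest of these models.

The model is the conformal fluid of Bemfica, Disconzi, and Noronha \cite{BDN18}, with energy-momentum tensor
\begin{equation}\label{E:T}
\mathcal T_{\alpha\beta}=(\varepsilon+A)\big(u_\alpha u_\beta+\tfrac13\Proj_{\alpha\beta}\big)-\upeta\upsigma_{\alpha\beta}+u_\alpha Q_\beta+u_\beta Q_\alpha,
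\end{equation}
where $\Proj_{\alpha\beta}=g_{\alpha\beta}+u_\alpha u_\beta$ and
\begin{gather*}
A=3\upchi\big(u^\mu\nabla_\mu\log\uptheta+\tfrac13\nabla_\mu u^\mu\big),\qquad
Q_\alpha=\uplambda\big(\Proj^\mu_\alpha\nabla_\mu\log\uptheta+u^\mu\nabla_\mu u_\alpha\big),\\
\upsigma_{\alpha\beta}=\Proj_\alpha^\mu\nabla_\mu u_\beta+\Proj_\beta^\mu\nabla_\mu u_\alpha-\tfrac23\Proj_{\alpha\beta}\nabla_\mu u^\mu .
\end{gather*}
Here $g$ is the Minkowski metric on $\bR\times\bT^3$, with $\bT^3=\bR^3/(2\pi\bZ)^3$. The energy density $\varepsilon$ and the temperature $\uptheta$ are related by $\varepsilon=\varepsilon_0\uptheta^4$, with $\varepsilon_0>0$ constant. The four-velocity $u=(u^0,\vec u)$ is future-directed, and the transport coefficients $\upeta,\upchi,\uplambda$ are functions of $\varepsilon$. The fluid evolves by
\begin{equation}\label{E:Div}
\nabla_\alpha\mathcal T^\alpha_\beta=0,\qquad u^\alpha u_\alpha=-1 .
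\end{equation}
Our two results involve the numbers
\begin{equation}\label{E:sigma}
r_*=\frac{1+\sqrt{57}}4,\qquad \sigma=r_*-2=0.13745\ldots,\qquad 2\sigma^2+7\sigma=1 .
\end{equation}

\begin{theorem}\label{T:main}
Let $\upeta:(0,\infty)\to(0,\infty)$ be smooth, $\upchi=a_1\upeta$, and $\uplambda=a_2\upeta$, with constants $a_1>4$ and $a_2\ge 3a_1/(a_1-1)$. Let $r>r_*$. Prescribe $(\varepsilon,\vec u)\in H^r(\bT^3)$ and $\partial_t(\varepsilon,\vec u)\in H^{r-1}(\bT^3)$ at $t=0$, and let $K$ be an upper bound for their norms and for $1/\varepsilon>0$.

Then there is $T_0=T_0(K,r)>0$ such that \eqref{E:Div} has a solution with these data, with $\varepsilon>0$, and with
\[
(\varepsilon,u)\in\bigcap_{j=0}^2C^j([0,T_0],H^{r-j}),\qquad \partial(\varepsilon,u)\in L^2([0,T_0],L^\infty).
\]
These norms and $\sup1/\varepsilon$ are bounded in terms of $K$ and $r$. The solution is unique among those in $C^0H^r\cap C^1H^{r-1}$ with $\varepsilon>0$ and $\partial(\varepsilon,u)\in L^1L^\infty$. It depends continuously on the data in $C^0H^r\cap C^1H^{r-1}$.
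\end{theorem}

\begin{theorem}\label{T:ill}
Let the coefficients be as in Theorem \ref{T:main}, with $a_2>3a_1/(a_1-1)$. Let $2<r<r_*$ and $\bar\varepsilon>0$. For every $\epsilon>0$ there are $t_1\in(0,\epsilon)$ and a smooth solution of \eqref{E:Div} on $[0,t_1]\times\bT^3$ such that
\[
\|(\varepsilon-\bar\varepsilon,\vec u)(0)\|_{H^r}+\|\partial_t(\varepsilon,\vec u)(0)\|_{H^{r-1}}<\epsilon,\qquad \|\vec u(t_1)\|_{H^r}>1/\epsilon .
\]
\end{theorem}

By the energy estimate of Proposition \ref{P:energy}, the $L^1L^\infty$ norm of $\partial(\log\varepsilon,\vec u)$ for these solutions is unbounded as $\epsilon\to0$. Thus Theorem \ref{T:main} is false for every $r<r_*$ when $a_2>3a_1/(a_1-1)$. We leave two cases open. One is the endpoint $r=r_*$. The other is the optimality of $r_*$ when $a_2=3a_1/(a_1-1)$, where the fastest waves travel at the speed of light and do not steepen.

Local well-posedness for \eqref{E:Div} was first obtained in Gevrey classes \cite{BDN18,Dis19}. The result that we improve is due to Bemfica, Disconzi, Rodriguez, and Shao \cite{BDRS}: existence and uniqueness for $r>7/2$, for analytic $\upeta$ and the same range of $a_1,a_2$. Later work treats non-conformal fluids and gravity \cite{BDG,BDN22}, small global solutions \cite{Sro}, and continuous dependence below the top norm \cite{Patel}. These results rest on energy estimates and Sobolev embedding, a method whose limit is $r>5/2$. In that range the condition $\partial(\varepsilon,u)\in L^1L^\infty$ is automatic, so Theorem \ref{T:main} contains the theorem of \cite{BDRS}.

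For a quasilinear wave equation in three space dimensions with a single metric, dispersion lowers the exponent to $9/4$ \cite{BC}, to $13/6$ \cite{Tataru}, to $2+(2-\sqrt3)/2$ \cite{KR}, and finally to $2$ \cite{ST05}, which is optimal \cite{Lindblad}. The last two improvements use that the metric solves its own wave equation, and this fails when there are several speeds. For a two-dimensional Maxwell system, Schippa and Schnaubelt \cite{SS} reached the analogue of $13/6$ by diagonalization. For elastic waves, An, Chen, and Yin \cite{ACYin} proved ill-posedness at the analogue of $H^2$. An, Chen, and Yu \cite{ACYu} reached the analogue of $H^{2+}$ for the fast waves of certain materials, assuming one more derivative on the slow waves. They identified the effect of slow waves on the fast geometry as the obstacle. Theorem \ref{T:ill} shows that for \eqref{E:Div} this obstacle is real, and Theorem \ref{T:main} shows that it costs exactly $\sigma$ derivatives.

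Here is the origin of the exponent. Write $r=2+s$. A shear wave of frequency $\mu$ can be made to focus at each point of a fast sound ray at the instant when the ray passes. With unit $H^r$ norm it creates a waveguide of width $\mu^{-1}$ and depth $\mu^{-1-s}$, which traps fast waves of frequency $\lambda=\mu^{(3+s)/2}$. A trapped wave of unit $H^r$ norm has gradient $\mu\lambda^{-1/2-s}$, and this is large when $2s^2+7s<1$. We modulate the guide in time so that diffraction cancels, and the trapped wave then steepens as in Burgers' equation.

Waveguides of this kind, with prescribed coefficients, are the counterexamples to Strichartz estimates of Smith and Sogge \cite{SmSo} and Smith and Tataru \cite{ST02}. Ill-posedness through shock formation goes back to Lindblad \cite{Lindblad}. We also use the diffractive ansatz of nonlinear geometric optics \cite{Hunter} and the lens transform \cite{Carles}. The proof of Theorem \ref{T:main} refines Tataru's short-time method \cite{Tataru} by means of an interaction Morawetz estimate, a tool introduced in \cite{CKSTT}. The idea of combining such estimates with wave packets in a quasilinear problem appears in the work of Ifrim and Tataru \cite{IT} on Schr\"odinger flows.

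\section{A first-order system of equations}

Fix a reference temperature $\bar\uptheta>0$ and take as unknown
\[
U=(U^0,\vec U)=(\log(\uptheta/\bar\uptheta),\vec u)\in\bR^4 .
\]
Let $\sT^\alpha[U]\in\bR^4$ be the vector $(\mathcal T^{\alpha\mu})_\mu$ minus its value at $U\equiv0$. Then \eqref{E:Div} reads
\begin{equation}\label{E:cons}
\partial_\alpha\sT^\alpha[U]=0,\qquad \sT^\alpha[U]=B^{\alpha\beta}(U)\partial_\beta U+F^\alpha(U),
\end{equation}
with $B$ and $F$ smooth and $F(0)=0$. The principal symbol is $p(U,\zeta)=B^{\alpha\beta}(U)\zeta_\alpha\zeta_\beta$, and we write $\zeta=(-\tau,\xi)$.

At a state of rest, $A$ and $Q$ linearize to $\upchi(3\partial_tU^0+\operatorname{div}\vec U)$ and $\uplambda(\nabla U^0+\partial_t\vec U)$. There we obtain
\begin{equation}\label{E:p}
p=\upeta\begin{bmatrix}3a_1\tau^2+a_2|\xi|^2&-(a_1+a_2)\tau\xi^T\\ -(a_1+a_2)\tau\xi&(a_2\tau^2-|\xi|^2)I+\frac{a_1-1}3\xi\xi^T\end{bmatrix}.
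\end{equation}
On vectors $(0,\vec U)$ with $\vec U\perp\xi$, this matrix acts as $\upeta(a_2\tau^2-|\xi|^2)$. These are the shear waves, with speed $\cs=a_2^{-1/2}$. On the orthogonal complement its determinant is $\frac13\upeta^2|\xi|^4\mathcal D(\tau^2/|\xi|^2)$, where
\[
\mathcal D(z)=9a_1a_2z^2-6a_1(a_2+2)z+a_2(a_1-4).
\]
The discriminant is $144a_1(a_1a_2+a_1+a_2^2)>0$, and the roots $c_-^2<c_+^2$ are positive because $a_1>4$. Since $a_2>3$, their mean $(a_2+2)/(3a_2)$ lies strictly between $\cs^2$ and $1$. Moreover, $\mathcal D(1)=4(a_1a_2-3a_1-a_2)\ge0$. Hence
\[
0<c_-,\cs<c_+\le1,
\]
and $c_+<1$ exactly when $a_2>3a_1/(a_1-1)$.

By Lorentz covariance, for any $U$ and $\zeta\neq0$ the matrix $p(U,\zeta)$ is invertible off the cones
\begin{equation}\label{E:cones}
(u^\alpha\zeta_\alpha)^2=c^2\,\Proj^{\alpha\beta}\zeta_\alpha\zeta_\beta,\qquad c\in\{c_-,\cs,c_+\}.
\end{equation}
On these cones its kernel has dimension $1$, $2$, $1$, respectively, and the first two dimensions add if $c_-=\cs$. As $(u^0)^2>c^2\Proj^{00}$, the matrix $B^{00}$ is invertible. We may therefore replace $\partial_tU$ by the energy-momentum density $\cE=\sT^0[U]$. The pair $Z=(U,\cE)$ solves
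\begin{equation}\label{E:first}
\begin{aligned}
\partial_tU&=\mathsf a(U)\cE+\mathsf a^j(U)\partial_jU+\mathsf f(U),\\
\partial_t\cE&=\partial_i\big(\mathsf d^i(U)\cE+\mathsf d^{ij}(U)\partial_jU+\mathsf g^i(U)\big),
\end{aligned}
\end{equation}
with smooth coefficients and $\mathsf f(0)=\mathsf g^i(0)=0$. We set $\|Z\|_s=\|U\|_{H^s}+\|\cE\|_{H^{s-1}}$. For $s\geq 2$, and on sets bounded in $H^2\times H^1$, this is comparable to the norm of $(U,\partial_tU)$ in $H^s\times H^{s-1}$. In the variables $(|D|U,\cE)$, where $D=-\ii\nabla$, the principal part of \eqref{E:first} is $\partial_t+\ii\cA(U,D)$. The $8\times8$ matrix $\cA(U,\xi)$ is homogeneous of degree one in $\xi$.

\section{Diagonalization}

We write $\hat\xi=\xi/|\xi|$.

\begin{proposition}\label{P:diag}
For $\xi\ne0$ we have $\cA=\sum_kh_k\mathsf P_k$, with at most six distinct real eigenvalues $h_k(U,\xi)$ and smooth spectral projections $\mathsf P_k(U,\xi)$. Moreover:

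\noindent(i) $h_k=\mathsf v_k(U)\cdot\xi\pm|G_k(U)\xi|$, with $G_k$ positive definite;

\noindent(ii) $|\nabla_\xi h_k(U,\xi)-\nabla_\xi h_l(U,\eta)|\gtrsim|\hat\xi\wedge\hat\eta|$ for all $k,l$, locally uniformly in $U$.
\end{proposition}

\begin{proof}
The eigenspace of $\cA$ for the eigenvalue $\tau$ is isomorphic to $\ker p(U,(-\tau,\xi))$. Each cone \eqref{E:cones} is the null cone of a Lorentzian form for which $dt$ is timelike. Completing the square gives two distinct roots, of the form (i). Distinct cones meet only at the origin, so they give distinct roots. The dimensions of the eigenspaces are constant and add up to $8$, which proves the first claim.

The vector $(1,\nabla_\xi h_k)$ is proportional to the gradient in $\zeta$ of the form defining the cone. Its speed relative to $u$ is therefore $c$. So the left side of (ii) is bounded below if $h_k$ and $h_l$ come from different cones. If they come from the same cone, (i) shows that it is comparable to $|\hat\xi-\hat\eta|$ or to $|\hat\xi+\hat\eta|$.
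\end{proof}

From now on $U$ is defined on $[0,T_0]\times\bT^3$ with $T_0\le1$, and
\[
L(t)=1+\|\partial U(t)\|_{L^\infty},\qquad \partial=(\partial_t,\nabla).
\]
The plain norm $\|\cdot\|$ is the spatial $L^2$ norm or the operator norm on $L^2$. We use Littlewood--Paley projections $P_\lambda$, $\lambda=1,2,4,\dots$, and write $U_\lambda=P_\lambda U$.

Let $q(U,\xi)$ be homogeneous of degree $j$ in $\xi$. On functions of frequency $\sim\lambda$, the operator $q(U,D)$ is understood with a smooth cutoff to $|\xi|\sim\lambda$. Its kernel is then $\lambda^{3+j}K(U(t,x),\lambda(x-y))$, with $K$ smooth and rapidly decreasing in its second argument. Schur's test gives the following rules, with constants depending on $\|U\|_{L^\infty}$.
\begin{itemize}
\item The operator has norm $O(\lambda^j)$.
\item Adjoints and products are given by the adjoints and products of the symbols, up to errors $O(\lambda^{j-1}L)$, where $j$ is the total degree.
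\item The commutator with a function $a$ is $O(\lambda^{j-1}\|\nabla a\|_{L^\infty})$.
\end{itemize}
These rules also hold in $L^2$ spaces with polynomial weights that vary on scales $\gtrsim\lambda^{-1}$. In particular, if $(\partial_t+\ii h_k(U,D))w=f$, then $\big|\frac d{dt}\|w\|\big|\lesssim L\|w\|+\|f\|$.

\begin{definition}
A \emph{$\lambda$-wave} is a function $w$, possibly vector-valued, with spatial frequencies in $\lambda/4\le|\xi|\le4\lambda$, together with a choice of $h=h_k$. Its norm is
\[
\|w\|_X=\|w\|_{L^\infty L^2}+\|(\partial_t+\ii h(U,D))w\|_{L^2L^2}.
\]
\end{definition}

If $L\in L^2$, then smooth multipliers $m(D/\lambda)$ act boundedly on $\lambda$-waves.

\begin{corollary}\label{C:diag}
Let $W$ have frequencies in $\lambda/2\le|\xi|\le2\lambda$ and solve $(\partial_t+\ii\cA(U,D))W=F$. Then $W=\sum_kw_k$ with $\lambda$-waves $w_k$ such that $\sum_k\|w_k\|^2\sim\|W\|^2$ and
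\[
\|(\partial_t+\ii h_k(U,D))w_k\|\lesssim L\|W\|+\|F\| .
\]
\end{corollary}

\begin{proof}
Take $w_k=\tilde P_\lambda\mathsf P_k(U,D)W$, where the cutoff $\tilde P_\lambda$ equals $1$ on the frequencies of $W$. Use $\sum\mathsf P_k=I$ and $\mathsf P_k\cA=h_k\mathsf P_k$.
\end{proof}

\section{Energy estimates}

\begin{proposition}\label{P:energy}
Let $U$ be a smooth solution with $\|U\|_{L^\infty}+\|L\|_{L^1}\le M$, and let $s\ge2$. Then $\|Z(t)\|_s\lesssim_{M,s}\|Z(0)\|_s$. If also $\|L\|_{L^2}\le M$, then for $\lambda\ge2$ the pair $(U_\lambda,\lambda^{-1}\cE_\lambda)$ is a sum of at most six $\lambda$-waves of norm $\lesssim_{M,s}\lambda^{-s}\|Z(0)\|_s$.
\end{proposition}

\begin{proposition}\label{P:diff}
Let $U,\tilde U\in C^0H^2\cap C^1H^1$. Suppose that $U$ solves \eqref{E:cons}, that
\[
\partial_\alpha\sT^\alpha[\tilde U]=\partial_\alpha\cF^\alpha,
\]
and that both obey the bounds by $M$ in Proposition \ref{P:energy}. Then the conclusions of that proposition hold, with $s=0$, for
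\[
Z'=(e,E)=\big(U-\tilde U,\ \sT^0[U]-\sT^0[\tilde U]+\cF^0\big),
\]
with $\|Z'(0)\|_0+\|\cF\|_{L^2L^2}$ in place of $\|Z(0)\|_s$.
\end{proposition}

\begin{proof}[Proof of Propositions \ref{P:energy} and \ref{P:diff}]
Both $Z$ and $Z'$ solve a system
\[
\partial_te=\mathsf a(U)E+\mathsf a^j(U)\partial_je+R^0,\qquad \partial_tE=\partial_i\big(\mathsf d^i(U)E+\mathsf d^{ij}(U)\partial_je+R^i\big).
\]
For $Z$ we have $\|R\|_{H^s}\lesssim\|U\|_{H^s}$. For $Z'$ we have $\|R\|\lesssim(1+\|\partial\tilde U\|_{L^\infty})\|e\|+\|\cF\|$.

For $\lambda\geq2$, the function $W_\lambda=(|D|e_\lambda,E_\lambda)$ solves $(\partial_t+\ii\cA(U,D))W_\lambda=F_\lambda$. The source consists of terms $\lambda m_\lambda R$ and $\lambda[m_\lambda,a]g$. Here $m_\lambda=m(D/\lambda)$ with $m$ supported in an annulus, $a$ is a smooth function of $U$, and $g$ is $E$ or $\nabla e$. For $s\ge2$, the standard paraproduct estimate gives
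\[
\sum_\lambda\lambda^{2s}\|[m_\lambda,a]g\|^2\lesssim\|\nabla a\|_{L^\infty}^2\|g\|^2_{H^{s-1}}+\|g\|_{L^\infty}^2\|\nabla a\|^2_{H^{s-1}} .
\]
For $s=0$ we use the Calder\'on--Coifman--Meyer estimate $\|[\mathsf m(D),a]g\|\lesssim\|a\|_{\rm Lip}\|g\|_{H^{-1}}$, valid for symbols $\mathsf m$ of order zero \cite[\S3.6, \S4.1]{Taylor}. Applying it to $\sum\pm m_\lambda$ and averaging over the signs gives
\[
\sum_\lambda\|[m_\lambda,a]g\|^2\lesssim\|a\|_{\rm Lip}^2\|g\|^2_{H^{-1}} .
\]
In both cases,
\[
\Big(\sum_\lambda\lambda^{2s-2}\|F_\lambda\|^2\Big)^{1/2}\lesssim L\|(e,E)\|_s+\|R\|_{H^s}.
\]
The time derivative of $P_1(e,E)$ obeys the same bound. Let $w_{\lambda,k}$ be given by Corollary \ref{C:diag}, and apply Gr\"onwall's inequality to $\|P_1(e,E)\|^2+\sum_{\lambda,k}\lambda^{2s-2}\|w_{\lambda,k}\|^2$. This gives the energy bounds. The bounds for the $X$ norms then follow from Corollary \ref{C:diag}.
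\end{proof}

The system has the smooth symmetrizer $\sum\mathsf P_k^*\mathsf P_k$, so smooth data have smooth local solutions by the usual mollification argument \cite[\S5.2--5.3]{Taylor}. By Proposition \ref{P:energy}, these solutions persist as long as $\int L\,dt$ is finite.

\section{Strichartz estimates}

In this section $U$ is smooth, $\|U\|_{L^\infty}+\|L\|_{L^2}\le M$, and constants depend on $M$. Our goal is the following estimate.

\begin{proposition}\label{P:str}
Let $U$ be a smooth solution which also satisfies $\|Z(0)\|_{r_*}\le M$. Then every $\lambda$-wave, $\lambda\ge2$, obeys
\[
\|w\|_{L^2L^\infty}\lesssim\lambda^{1+\sigma}(\log\lambda)^{C}\|w\|_X .
\]
\end{proposition}

\subsection{Preliminaries}
We localize on scales $0<\theta,T\le1$ with $\lambda\theta^2T\ge1$, and put $\mu=(\lambda/T)^{1/2}$.

Cover the torus by cubes $Q$ of side $T$ and center $x_Q$, with bounded overlap. Let $\phi$ be the convolution of $\la x\ra^{-10}$ with a nonnegative Schwartz function whose Fourier transform has compact support. Then $\phi\sim\la x\ra^{-10}$ and $|\nabla\phi|\lesssim\phi$. Put $\phi_Q=\phi((x-x_Q)/T)$. We regard $w$ as periodic on $\bR^3$, so that $\phi_Qw\in L^2(\bR^3)$ and $\sum_Q\|\phi_Qw\|^2\sim\|w\|^2$.

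Cover the unit sphere by caps $C_\alpha$ of radius $\theta/10$ and center $e_\alpha$, with bounded overlap. Let $\chi_\alpha(\xi)$ be a corresponding partition of unity on $\lambda/4\le|\xi|\le4\lambda$. For a $\lambda$-wave $w$ set
\[
w_\alpha=\chi_\alpha(D)w,\qquad f=(\partial_t+\ii h(U,D))w,\qquad f_\alpha=(\partial_t+\ii h(U,D))w_\alpha .
\]
Then
\begin{equation}\label{E:falpha}
\sum_\alpha\|f_\alpha\|^2\lesssim\|f\|^2+\theta^{-2}L^2\|w\|^2 .
\end{equation}
To see this, expand the cut-off symbol $h$ in a rapidly convergent series of products $\lambda a(U)m(\xi/\lambda)$. Split each $a(U)$ at a small multiple of the frequency $\lambda\theta$. The high part is $O(L/(\lambda\theta))$ in $L^\infty$, and each of the two terms in its commutator with $\chi_\alpha(D)$ is square summable in $\alpha$. The commutator with the low part has norm $O(L/(\lambda\theta))$ and involves only the sectors adjacent to $\alpha$.

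Since $|\nabla\phi_Q|\lesssim\phi_Q/T$, the weighted energy inequality gives, for $|I|\le T$ and any $t_I\in I$,
\begin{equation}\label{E:local}
\sup_I\|\phi_Qw_\alpha\|^2\lesssim\mathsf E_\alpha:=\|\phi_Qw_\alpha(t_I)\|^2+T\|\phi_Qf_\alpha\|^2_{L^2(I)L^2}.
\end{equation}
We measure the roughness of $U$ on $Q$, as seen by the sector $\alpha$, by
\begin{gather*}
N_\alpha(t)=\lambda\sup\big\{|U(t,x+z)+U(t,x-z)-2U(t,x)|:\ x\in10Q,\ z\in B_\alpha\big\},\\
B_\alpha=\{|z\cdot e_\alpha|\le\theta/\mu,\ |z\wedge e_\alpha|\le1/\mu\}.
\end{gather*}
We always have
\begin{equation}\label{E:crude}
N_\alpha\lesssim(\lambda T)^{1/2}L .
\end{equation}

\subsection{A dispersive estimate}
Given $\Lambda\ge1/T$ and a continuous function $m(t)\ge1/T$, put
\[
n_0=1,\qquad n_1=(m/T)^{1/2},\qquad n_j=mT^{-1}(\Lambda/T)^{(j-2)/2}\quad(j\ge2).
\]
We write $\xi=(\xi_1,\xi')$.

\begin{lemma}\label{L:disp}
Let $a(t,x,\xi)$ be real, with $|\nabla_x^j\nabla_\xi^la|\lesssim_{j,l}n_j\Lambda^{1-l}$ for all $j,l$. Let $\Omega\subset\bR^3$ be bounded, open, and convex, and let $\chi\in C_c^\infty(\Omega)$. Assume $\pm\nabla^2_{\xi'}a\gtrsim\Lambda^{-1}$ for $\xi\in\Lambda\Omega$. Let $S(t,s)$ be the unitary propagator of $\partial_t+\ii a^w$, where $a^w$ is the Weyl quantization.

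There is $c_0>0$ such that, whenever $|\int_s^tm|\le c_0$, the kernel of $\chi(D/\Lambda)S(t,s)\chi(D/\Lambda)$ is
\[
O\big(\Lambda^2\tau^{-1}\la|x-y|/\tau\ra^{-10}\big),\qquad\tau=|t-s|+\Lambda^{-1}.
\]
\end{lemma}

\begin{proof}
Note that $\tau\le2T$ and $n_1\le m$. Rescale $x$ by $\ell=(\tau/\Lambda)^{1/2}$ and $\xi$ by $1/\ell$, and put $R=\Lambda\ell=\tau/\ell\ge1$. In the new variables, each derivative of $a$ of order at least two is $O(m)$ if it contains an $x$-derivative, and $O(1/\tau)$ otherwise. So all these derivatives are bounded in $L^1([s,t];L^\infty)$.

For such symbols the Hamilton flow $z\mapsto(x_t(z),\xi_t(z))$ is bi-Lipschitz, and the normalized Gaussian $\gamma_z$ centered at $z=(x_0,\xi)$ satisfies
\[
|S(t,s)\gamma_z(x)|\lesssim_N\la x-x_t(z)\ra^{-N}
\]
for all $N$ \cite{KT,MMT}. (After a phase space translation along the trajectory, the symbol vanishes to second order at the origin. Commuting with $x$ and $D$ then shows that Schwartz seminorms stay bounded.)

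Expand $\chi(D/R)\delta_y$ in Gaussians and integrate in $x_0$. In the original normalization, the kernel of $S(t,s)\chi(D/\Lambda)$ is then bounded by
\[
\ell^{-3}\int\la\operatorname{dist}(\xi,R\operatorname{supp}\chi)\ra^{-N}\la x-x_t(y,\xi)\ra^{-N}d\xi,
\]
with $x,y,\xi$ the rescaled variables. Since $|x_t-y|\lesssim R$, we can extract the factor $\la|x-y|/R\ra^{-10}$. It remains to show that the integral is $O(R)$, because $\ell^{-3}R=\Lambda^2/\tau$.

This is clear if $|t-s|\le1/\Lambda$, since then $R\sim1$. Otherwise take an open convex set $\Omega'\Subset\Omega$ containing $\operatorname{supp}\chi$. The region $\xi\notin R\Omega'$ contributes $O(1)$. Trajectories starting in $R\Omega'$ stay in $R\Omega$, and the linearized flow gives
\[
\frac{\partial x_t'}{\partial\xi'}=\int_s^t\nabla_{\xi'}^2a\,dt'+O(c_0).
\]
This matrix is uniformly definite for small $c_0$. So $\xi'\mapsto x_t'$ is bi-Lipschitz on each slice $\xi_1=\text{const}$ of $R\Omega'$. The $\xi'$ integral is $O(1)$, and the $\xi_1$ integral gives $O(R)$. Finally, the left factor $\chi(D/\Lambda)$ is a convolution at scale $1/\Lambda\le\tau$ and preserves the bound.
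\end{proof}

\subsection{Localized estimates}

\begin{proposition}\label{P:local}
Let $|I|\le T$, and suppose that $|U-\bar U|\lesssim\theta^2$ on $I\times20Q$ for some constant $\bar U$. Then every $\lambda$-wave satisfies
\[
\|w\|^2_{L^2(I)L^\infty(Q)}\lesssim\lambda^2\log\lambda\sum_\alpha\big(1+T\|N_\alpha\|^2_{L^2(I)}\big)\mathsf E_\alpha .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: one sector.} Rotate so that $e_\alpha=(1,0,0)$, and let $V_\alpha=\nabla_\xi h(\bar U,e_\alpha)$. Change variables by
\[
x=tV_\alpha+(\theta^2\tilde x_1,\theta\tilde x'),\qquad U=\bar U+\theta^2\tilde U,\qquad\Lambda=\lambda\theta^2 .
\]
The symbol $h$ becomes
\[
\tilde h(\tilde U,\tilde\xi)=\theta^{-2}\big[h(\bar U+\theta^2\tilde U,\tilde\xi_1,\theta\tilde\xi')-V_\alpha\cdot(\tilde\xi_1,\theta\tilde\xi')\big].
\]
By Euler's identity, $h(\bar U,\xi)-V_\alpha\cdot\xi$ vanishes to second order on the ray through $e_\alpha$. Hence, for bounded $\tilde U$ and $|\tilde\xi'|\le\tilde\xi_1$, the function $\tilde h$ is a symbol of degree one, uniformly in $\theta$. Its Hessian in $\tilde\xi'$ is uniformly definite by Proposition \ref{P:diag}(i). The sector now lies in $\{\tilde\xi_1\sim\Lambda,\ |\tilde\xi'|\le\tilde\xi_1/4\}$, and $B_\alpha$ has size $(T/\Lambda)^{1/2}$ in every direction.

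Let $\varphi$ be an even bump function of integral one, adapted to and supported in $\frac12B_\alpha$. Set $\tilde U^\flat=\varphi*\varphi*\tilde U$ and $m=N_\alpha+1/T$. The function $\varphi*\varphi$ is even, and the second derivatives of $\varphi$ are even with integral zero. Therefore, on $5Q$,
\[
\Lambda|\tilde U-\tilde U^\flat|\le N_\alpha,\qquad|\tilde\nabla^j\tilde U^\flat|\lesssim n_j\quad(j=0\text{ and }j\ge2).
\]
The bound for $j=1$ follows on $3Q$ by interpolation. The hypothesis on $U$ gives $m\lesssim\Lambda$, so $n_in_j\lesssim n_{i+j}$. Also $T^{-j}\le n_j$.

Let $\psi,\psi^*$ be cutoffs at scale $T$, equal to $1$ on $Q,2Q$ and supported in $2Q,3Q$, respectively. Choose $\chi$ equal to $1$ near the rescaled sector, and choose $\beta$, supported in $|\tilde\xi'|\le\tilde\xi_1$, equal to $1$ on a convex neighborhood of $\operatorname{supp}\chi$. By the bounds above,
\[
a_\alpha=\tilde h(\psi^*\tilde U^\flat,\tilde\xi)\beta(\tilde\xi/\Lambda)
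\]
satisfies the hypotheses of Lemma \ref{L:disp}. Replacing $\tilde U$ by $\tilde U^\flat$ costs $N_\alpha$, commuting with $\psi$ costs $1/T$, and passing to the Weyl quantization costs $n_1\le m$. Thus $G_\alpha=(\partial_t+\ii a_\alpha^w)(\psi w_\alpha)$ obeys
\[
\|G_\alpha\|\lesssim m\|\phi_Qw_\alpha\|+\|\phi_Qf_\alpha\| .
\]

\emph{Step 2: Duhamel's formula.} Return to the original variables. Let $S_\alpha$ be the propagator of $a_\alpha^w$, and let $\chi'_\alpha$ denote the multiplier $\chi(\tilde D/\Lambda)$. Kernel bounds give
\[
\|(1-\chi_\alpha')\psi w_\alpha\|_{L^\infty}\lesssim\lambda^{3/2}(\lambda\theta T)^{-2}\|\phi_Qw_\alpha\| .
\]
There are $O(\theta^{-2})$ sectors and $(\lambda T)^{1/2}\theta^{-1}\le(\lambda\theta T)^2$, so the sum of these terms satisfies the claimed estimate. It remains to bound $\sum_\alpha\chi'_\alpha\psi w_\alpha$.

For each $\alpha$, divide $I$ into $O(1+T\|N_\alpha\|^2_{L^2(I)})$ intervals $J$ with $\int_Jm\le c_0$, and let $t_J$ be the left endpoint of $J$. Define
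\[
\mathcal S(g,G)=\sum_{\alpha,J}1_J(t)\chi_\alpha'\Big(S_\alpha(t,t_J)g_{\alpha J}+T^{-1/2}\int_{t_J}^tS_\alpha(t,s)G_{\alpha J}(s)\,ds\Big)
\]
on the Hilbert space $\bigoplus_{\alpha,J}\big(L^2\oplus L^2(J;L^2)\big)$. Our function is the image of $g_{\alpha J}=\psi w_\alpha(t_J)$ and $G_{\alpha J}=T^{1/2}G_\alpha$. By \eqref{E:local}, the squared norm of this vector is bounded by a multiple of the sum in the statement. So it suffices to show that $\mathcal S\mathcal S^*:L^2L^1\to L^2L^\infty$ has norm $O(\lambda^2\log\lambda)$.

\emph{Step 3: summing the sectors.} Put $z(e)=x-y-(t-s)\nabla_\xi h(\bar U,e)$. By unitarity and Lemma \ref{L:disp}, the kernel of $\mathcal S\mathcal S^*$ is bounded by a multiple of
\[
\frac{\lambda^2}\tau\sum_\alpha\Big\la\frac{|z(e_\alpha)\cdot e_\alpha|}{\theta^2\tau}+\frac{|z(e_\alpha)|}{\theta\tau}\Big\ra^{-10}.
\]
The function $z(e)\cdot e=(x-y)\cdot e-(t-s)h(\bar U,e)$ has gradient $z(e)$ and Hessian $O(\tau)$. The sum is therefore at most a multiple of
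\[
\theta^{-2}\int_{S^2}\Big\la\frac{z(e)\cdot e}{\theta^2\tau}\Big\ra^{-2}de .
\]
By Proposition \ref{P:diag}(i), the change of variable $e'=G_ke/|G_ke|$ makes $|z(e)\cdot e|$ comparable to $|\Xi\cdot e'\mp(t-s)|$, with $\Xi$ independent of $e'$. Treating $|\Xi|\le|t-s|/2$ and $|\Xi|>|t-s|/2$ separately, we find that the integral is $O(\min(1,\theta^2\tau/|t-s|))$. The kernel is thus $O(\lambda^2\min(\lambda,|t-s|^{-1}))$, and Young's inequality in time completes the proof.
\end{proof}

For $\theta=1$ the hypothesis on $U$ is automatic, and we recover an estimate of the type proved in \cite{Tataru}.

\begin{corollary}\label{C:tat}
Let $\omega\ge1$. Suppose that $U=U^\flat+U^\sharp$, with $\|\nabla^2U^\flat\|_{L^2L^\infty}\lesssim\omega^2$ and $\lambda\|U^\sharp\|_{L^2L^\infty}\lesssim\omega$. Then every $\lambda$-wave obeys
\[
\|w\|_{L^2L^\infty}\lesssim\lambda(\omega\log\lambda)^{1/2}\|w\|_X .
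\]
\end{corollary}

\begin{proof}
For $\lambda\le\omega$ this is Bernstein's inequality. Otherwise take $\theta=1$ and $T=1/\omega$. Then $N_\alpha\lesssim T\|\nabla^2U^\flat\|_{L^\infty}+\lambda\|U^\sharp\|_{L^\infty}$. Sum Proposition \ref{P:local} over $Q$ and over $O(\omega)$ intervals.
\end{proof}

\subsection{An interaction estimate}
For the rest of this section $U$ is as in Proposition \ref{P:str}, $\lambda$ is large, and
\begin{equation}\label{E:param}
\omega=\lambda^{2\sigma},\qquad T=1/\omega,\qquad\mu=\lambda^{1/2+\sigma},\qquad\theta=\mu^{-\sigma}.
\end{equation}
By \eqref{E:sigma} and $\frac3{22}<\sigma<\frac16$,
\begin{equation}\label{E:ident}
\begin{gathered}
\lambda\theta/\mu=\lambda\mu^{-1-\sigma}=\omega,\qquad\theta^2=T^{1/2+\sigma},\qquad\lambda\theta^2T=\omega^2,\\
\theta^{-2}\le\omega,\qquad\omega^3\le\lambda,\qquad\lambda^3\le\omega^{11}.
\end{gathered}
\end{equation}
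Proposition \ref{P:energy} bounds $U$ in $L^\infty H^{r_*}$ and $\partial_tU$ in $L^\infty H^{r_*-1}$. Hence $U$ is bounded in $C^{1/2+\sigma}$ in space and time, and Proposition \ref{P:local} applies with these values of $\theta$ and $T$.

The next lemma says that two waves rarely meet unless their frequencies are nearly parallel.

\begin{lemma}\label{L:inter}
Let $w$ be a $\lambda$-wave and $v$ a $\nu$-wave, both of norm $O(1)$, with $\omega^2\le\nu\le\lambda$. Put $v_e=\nu^{-1}e\wedge\nabla v$ and
\[
\mathcal I_v(t)=\sum_{Q,\alpha}\|\phi_Qw_\alpha(t)\|^2\min_{e\in C_\alpha}\|\phi_Qv_e(t)\|^2 .
\]
Then $\int_0^{T_0}\mathcal I_v\,dt\lesssim T$.
\end{lemma}

\begin{proof}
Let $h$ and $h'$ be the symbols of $w$ and $v$, with their frequency cutoffs. On $\bT^3\times\bT^3$ put $W=w(x)\otimes v(y)$ and
\begin{gather*}
H=h(U(x),D_x)+h'(U(y),D_y),\\
\mathsf B_j=\partial_{\xi_j}h(U(x),D_x)-\partial_{\xi_j}h'(U(y),D_y).
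\end{gather*}
Then $(\partial_t+\ii H)W$ is $O(1)$ in $L^2L^2$.

Let $\mathsf w(s)=T^{-1}\sum_{i\in\bZ}\la(s+2\pi i)/T\ra^{-2}$, and let $a$ be a periodic primitive of $\mathsf w$ minus its mean. The function $a$ and the mean of $\mathsf w$ are $O(1)$, and $a''=O(T^{-2})$. We evaluate $a$ and $\mathsf w$ at $x_j-y_j$. The operators $H-H^*$, $[H,\mathsf B_j]$, and $\partial_t\mathsf B_j$ are $O(L)$. Taylor expansion of $a$ in the kernel of $H$ gives
\[
\ii[H,a]=a'\mathsf B_j+O(\nu^{-1}T^{-2}).
\]
Also $\mathsf B_j^*\mathsf w=\mathsf w\mathsf B_j+O(\nu^{-1}T^{-2}+\nu^{-1}T^{-1}L)$. Since $\nu T^2\ge1$, we obtain
\[
\frac d{dt}\operatorname{Re}\la a\mathsf B_jW,W\ra=\la\mathsf w\mathsf B_jW,\mathsf B_jW\ra+O_{L^1_t}(1).
\]
The functional on the left is bounded. The periodization of $\sum_Q\phi_Q(x)^2\phi_Q(y)^2$ is $O(T\mathsf w)$. Hence
\begin{equation}\label{E:mor}
\int\sum_{Q,j}\|\phi_Q(x)\phi_Q(y)\mathsf B_jW\|^2dt\lesssim T .
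\end{equation}

Now replace $U$ by $U(t,x_Q)$ in $\mathsf B_j$, and commute the weights inside. We have
\[
|U(t,x)-U(t,x_Q)|\lesssim T^{1/2}\la(x-x_Q)/T\ra,\qquad(\nu T)^{-1}\le T .
\]
So the squared errors sum over $Q$ to $O(T)$ at each time. The functions $\phi_Qw$ and $\phi_Qv$ still have frequencies $\sim\lambda$ and $\sim\nu$. By Plancherel's theorem and Proposition \ref{P:diag}(ii), \eqref{E:mor} implies
\[
\int\sum_Q\iint|\hat\xi\wedge\hat\eta|^2\,|\widehat{\phi_Qw}(\xi)|^2\,|\widehat{\phi_Qv}(\eta)|^2\,d\xi\,d\eta\,dt\lesssim T .
\]
Decomposing the $\xi$ integral into sectors gives
\[
\int\sum_{Q,\alpha}\|\chi_\alpha(D)\phi_Qw\|^2\min_{e\in C_\alpha}\|\nu^{-1}e\wedge\nabla(\phi_Qv)\|^2dt\lesssim T .
\]
Finally, we commute $\phi_Q$ back outside. The squared errors sum to $O((\nu T)^{-2})$ for $v$ and to $O(\theta^{-2}(\lambda\theta T)^{-2})$ for $w$. Both are $O(T)$ by \eqref{E:ident}.
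\end{proof}

\subsection{Proof of Proposition \ref{P:str}}
Let $\|w\|_X=1$. We must show that $\|w\|_{L^2L^\infty}^2\lesssim\lambda^2\omega(\log\lambda)^C$. Divide $[0,T_0]$ into intervals $I$ of length $T$, and possibly one shorter interval. Call $I$ \emph{good} if
\[
|I|=T\qquad\text{and}\qquad\int_IL^2dt\le\omega^3/\lambda .
\]

\emph{The other intervals.} There are $O(\lambda/\omega^3)$ of them. Divide them into pieces of length at most $T'=(\omega/\lambda)^{1/2}\le T$. Apply Proposition \ref{P:local} with scales $(1,T')$ in place of $(\theta,T)$, and use \eqref{E:crude}. Their total contribution is at most a multiple of
\[
\lambda^2\log\lambda\Big(\frac\lambda{\omega^3}\frac T{T'}+\lambda T'^2\Big)=\lambda^2\log\lambda\,\big(\lambda^{3/2}\omega^{-9/2}+\omega\big).
\]
This is $O(\lambda^2\omega\log\lambda)$ by \eqref{E:ident}.

\emph{The good intervals.} Here we apply Proposition \ref{P:local} with the scales \eqref{E:param}. By \eqref{E:crude}, $T\|N_\alpha\|^2_{L^2(I)}\lesssim\omega$. So by \eqref{E:falpha}, the terms containing $f_\alpha$ add up to $O(\omega T\theta^{-2})=O(\omega)$. The terms $\|\phi_Qw_\alpha(t_I)\|^2$ also add up to $O(\omega)$. It remains to choose the times $t_I$ so that
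\begin{equation}\label{E:goal}
\sum_{I,Q,\alpha}T\|N_\alpha\|^2_{L^2(I)}\|\phi_Qw_\alpha(t_I)\|^2\lesssim\omega(\log\lambda)^C .
\end{equation}

The frequencies of $U$ below $\omega^2$ contribute $O(\lambda\mu^{-2}\omega^2L)=O(\omega L)$ to $N_\alpha$. Those above $\lambda/\omega$ also contribute $O(\omega L)$. Consider $\omega^2<\nu\le\lambda/\omega$ and any $e\in C_\alpha$. Each $z\in B_\alpha$ lies within $O(\theta/\mu)$ of its projection on $e^\perp$, and $\lambda\theta/\mu=\omega$. So $U_\nu$ contributes at most a multiple of
\begin{equation}\label{E:Nnu}
\omega L+\min\Big(\frac\lambda\mu\|e\wedge\nabla U_\nu\|_{L^\infty(20Q)},\ \frac\lambda{\mu^2}\|e\wedge\nabla(\nabla U_\nu)\|_{L^\infty(20Q)}\Big).
\end{equation}

By Proposition \ref{P:energy}, the functions $\nu^{r_*}U_\nu$ and $\nu^{r_*-1}\nabla U_\nu$ are sums of boundedly many $\nu$-waves of norm $O(1)$. Let $\mathcal V$ be the list of these $O(\log\lambda)$ waves, for all $\nu$ in our range. We use the first entry of the minimum in \eqref{E:Nnu} if $\nu\ge\mu$, and the second if $\nu<\mu$. Since $\lambda\mu^{-1}\min(1,\nu/\mu)\nu^{-\sigma}\le\omega$, we get
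\[
N_\alpha\lesssim\omega L\log\lambda+\omega\sum_{v\in\mathcal V}\nu^{-1}\|v_e\|_{L^\infty(20Q)} .
\]
Here $e\in C_\alpha$ may be chosen separately for each $v$.

Apply Proposition \ref{P:local} to the $\nu$-wave $v_e$, with scales $(1,T)$, on the cubes that meet $20Q$. As $I$ is good and $\nu\le\lambda/\omega$, \eqref{E:crude} shows that the factor $1+T\|N\|^2_{L^2(I)}$ is $O(1+\nu T^2\omega^3/\lambda)=O(1)$. Hence
\[
\nu^{-2}\|v_e\|^2_{L^2(I)L^\infty(20Q)}\lesssim\log\lambda\,\big(\|\phi_Qv_e(t_I)\|^2+T\|g_v\|^2_{L^2(I)}\big),
\]
where $g_v(t)=L+\|(\partial_t+\ii h'(U,D))v\|$ is $O(1)$ in $L^2_t$.

Choose $t_I$ to minimize $\sum_{v\in\mathcal V}\mathcal I_v$ on $I$, and then choose $e$ to minimize $\|\phi_Qv_e(t_I)\|$. By Lemma \ref{L:inter}, $\sum_I\sum_v\mathcal I_v(t_I)\lesssim\log\lambda$. The left side of \eqref{E:goal} is thus at most a multiple of
\[
T\omega^2(\log\lambda)^2\sum_I\Big(\|L\|^2_{L^2(I)}+\sum_{v\in\mathcal V}\big(\mathcal I_v(t_I)+T\|g_v\|^2_{L^2(I)}\big)\Big)\lesssim\omega(\log\lambda)^3 .
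\]
This proves \eqref{E:goal} and the proposition. \qed

\section{Local existence and uniqueness}

We now prove Theorem \ref{T:main}. The change of variables from $(\varepsilon,\vec u,\partial_t\varepsilon,\partial_t\vec u)$ to $Z$ is a homeomorphism in $H^r\times H^{r-1}$ and respects the bounds in the statement. So we work with $Z$.

\subsection{A uniform time of existence}
Let $U$ be a smooth solution with $\|Z(0)\|_r\le K$, and suppose that $\|\partial U\|_{L^2([0,T_0])L^\infty}\le1$. Propositions \ref{P:energy} and \ref{P:str} apply with $M=M(K)$. Together with Bernstein's inequality they give
\[
\lambda\|U_\lambda\|_{L^2L^\infty}+\|\cE_\lambda\|_{L^2L^\infty}\lesssim_K\min\big(T_0^{1/2}\lambda^{1/2},\ \lambda^{r_*-r}(\log2\lambda)^C\big).
\]
The sum over $\lambda$ tends to zero with $T_0$. By \eqref{E:first}, $\|\partial U\|_{L^2L^\infty}\le1/2$ if $T_0=T_0(K,r)$ is small. By continuity, every smooth solution with $\|Z(0)\|_r\le K$ exists on $[0,T_0]$ and obeys this bound.

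\subsection{Convergence and continuous dependence}
We use the frequency envelope form of the Bona--Smith argument, as in \cite{ITprimer}. Given data $Z_0$, let $Z^j$ be the smooth solution with data $P_{\le2^j}Z_0$. Put
\[
c_j=\sum_i2^{-|i-j|}\|P_{2^i}Z_0\|_r ,
\]
a sequence in $\ell^2$. Propositions \ref{P:energy} and \ref{P:diff} give, uniformly on $[0,T_0]$,
\[
\|Z^j\|_{r+1}\lesssim2^jc_j,\qquad\|Z^{j+1}-Z^j\|_0\lesssim2^{-jr}c_j .
\]
Hence $\|P_{2^i}(Z^{j+1}-Z^j)\|_r\lesssim2^{-|i-j|}c_j$. So $Z^j$ converges in $\|\cdot\|_r$, uniformly in time, to a solution $Z$, and
\begin{equation}\label{E:tail}
\sup_t\|Z-Z^j\|_r^2\lesssim\sum_{i\ge j}c_i^2 .
\end{equation}
The bound on $\partial U$ in $L^2L^\infty$ passes to the limit, and the equation gives $\partial_t^2U\in C^0H^{r-2}$.

The right side of \eqref{E:tail} tends to zero uniformly on compact sets of data. For fixed $j$, the solution $Z^j$ depends continuously on $Z_0$, by interpolation between Propositions \ref{P:energy} and \ref{P:diff}. This proves continuous dependence. Uniqueness is Proposition \ref{P:diff} with $\cF=0$. \qed

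\section{Norm inflation}

We now prove Theorem \ref{T:ill}. Choose $\bar\uptheta$ so that $U=0$ is the given state of rest.

\subsection{Parameters}
Put $c=c_+<1$, $b=1-c^2$, and $s=r-2\in(0,\sigma)$. We use the coordinates $(t,y,x')$, where $y=x^1-ct$ and $x'=(x^2,x^3)$, and we take $\partial_t$ at fixed $y$. Fix a small $\delta\in(0,s)$ depending only on $r$, and an integer $n\ge2/\delta$.

Auxiliary objects $\tau_1$, $\rho$, $A$, $\ell_0$ will be chosen in this order, depending on $\epsilon$. Implicit constants may depend on them. Then we let $\lambda\to\infty$. In this section,
\[
\ell=\ell_0\lambda^{-1/2-s},\qquad\omega=\frac c{\lambda\ell^2}\sim\lambda^{2s},\qquad\mu=\frac{\lambda^{-2\delta}}\ell,\qquad d=\frac{\omega^2}{\mu^2}.
\]
The fast pulse will have frequency $\lambda$ and width $\ell$. The guide will have frequency $\mu$ and amplitude $d$.

We write $X\lessapprox Y$ for $X\lesssim\lambda^{C\delta}Y$ with an absolute constant $C$. Since $s<5/36$,
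\begin{equation}\label{E:small}
\mu d,\quad\frac d\ell,\quad\frac\omega{\lambda\ell},\quad\frac{\omega^2}\lambda,\quad\lambda d^2,\quad\lambda d^2\mu^{1/2}\quad\lessapprox\ \lambda^{-1/12}.
\end{equation}
The condition $s<\sigma$ is needed for
\begin{equation}\label{E:guidesmall}
d\mu^{r-1}\lessapprox\lambda^{(2s^2+7s-1)/2}.
\end{equation}
We take $\delta$ so small that \eqref{E:guidesmall} tends to zero and that all quantities $\lessapprox\lambda^{-1/12}$ below are $O(\lambda^{-\delta})$.

\subsection{The profile}
On $\bR_Y\times\bR^2_X$ let
\[
\cH=\tfrac12\big(\partial_Y^{-1}\Delta_X+|X|^2\partial_Y\big),\qquad\cR_\vartheta=e^{-\vartheta\cH}.
\]
At $Y$-frequency $k\ne0$, the operator $\cH$ is a two-dimensional harmonic oscillator with spectrum $\ii\operatorname{sgn}(k)\{1,2,\dots\}$. So $\cR_\vartheta$ is real, unitary, and $2\pi$-periodic. It commutes with $\partial_Y$ and with $S=2Y\partial_Y+X\cdot\nabla_X$, and it rotates the pair $(\partial_{X_j},X_j\partial_Y)$.

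Define $\|v\|^2_{\cX^N}=\sum\|\Gamma v\|^2$, where $\Gamma$ runs over all products of at most $N$ of these six vector fields. Then $\cR_\vartheta$ is a strongly continuous group of isometries of $\cX^N$. We fix $N=n+100$.

Let $\chi$ be an even cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
\[
P=\chi(\lambda^{-\delta}D_Y)-\chi(\lambda^\delta D_Y).
\]
This operator commutes with $\cR_\vartheta$ and with all the fields except $S$. Its iterated commutators with $S$ are uniformly bounded multipliers. Also $P\to1$ strongly on $\cX^N$ as $\lambda\to\infty$.

Let $v_0=g_0(Y)\chi(|X|)$, with $0\ne g_0\in C_c^\infty$ and $0\le\chi\le1$. Let $v_B$ solve Burgers' equation
\[
\partial_\tau v_B+v_B\partial_Yv_B=0,\qquad v_B(0)=v_0 .
\]
It is smooth and compactly supported for $\tau<\tau_*=1/\max(-g_0')$. For $|X|\le1$ it does not depend on $X$, its $L^2_Y$ norm is conserved, and its gradient blows up at $\tau_*$. Hence
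\begin{equation}\label{E:blow}
\big\||\partial_Y|^rv_B(\tau)\big\|\to\infty\qquad\text{as }\tau\to\tau_* .
\end{equation}

\begin{lemma}\label{L:profile}
For every $\tau_1<\tau_*$ there is $\eta>0$ with the following property. Let $\lambda$ be large. Let $\vartheta$ be continuous on $[0,\tau_1]$, with $\operatorname{dist}(\vartheta,2\pi\bZ)\le\eta$ outside a set of measure $\eta$. Then the solution of
\[
\partial_\tau v+\cR_\vartheta^{-1}P(f\partial_Yf)=0,\qquad f=P\cR_\vartheta v,\qquad v(0)=v_0,
\]
exists on $[0,\tau_1]$ and satisfies $\|v-v_B\|_{\cX^N}\le1$.
\end{lemma}

\begin{proof}
The equation is an ordinary differential equation in $\cX^N$. The commutator of each field with $\partial_Y$ is a multiple of $\partial_Y$, and $\cX^2\subset L^\infty$. So $\cX^N$ is an algebra. Leibniz' rule and one integration by parts give
\[
|\la P(f\partial_YPg),g\ra_{\cX^N}|\lesssim\|f\|_{\cX^N}\|g\|^2_{\cX^N},
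\]
uniformly in $\lambda$. Therefore $\mathsf D=\|v-v_B\|_{\cX^N}$ obeys
\begin{gather*}
\mathsf D'\lesssim(\|v_B\|_{\cX^{N+1}}+\mathsf D)\mathsf D+\mathsf R,\\
\mathsf R=\|\cR_\vartheta^{-1}P(f_B\partial_Yf_B)-v_B\partial_Yv_B\|_{\cX^N},
\end{gather*}
where $f_B=P\cR_\vartheta v_B$. The function $\mathsf R$ is bounded. The set $v_B([0,\tau_1])$ is compact in $\cX^{N+1}$. So by strong continuity, $\mathsf R$ is as small as we like wherever $\operatorname{dist}(\vartheta,2\pi\bZ)\le\eta$, once $\eta$ and $1/\lambda$ are small. Thus $\int\mathsf R\,d\tau$ is small, and Gr\"onwall's inequality applies.
\end{proof}

Let $\rho>0$ be a smooth $2\pi$-periodic function with all but a fraction $\eta/(20(1+\tau_1))$ of its mass within $\eta$ of $2\pi\bZ$. Let $\gamma\in\bR$ be the constant defined in \eqref{E:gamma} below, which depends only on the equations and on $\bar\varepsilon$. Define $\vartheta(t)$ and $\tau(t)$ by
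\[
\dot\vartheta=\omega\varrho^{-2},\qquad\dot\tau=Ae^{-\gamma t}\varrho^{-1},\qquad\varrho(t)=\rho(\vartheta(t)),\qquad\vartheta(0)=\tau(0)=0 .
\]
Take $A$ so large that, for every $\omega$, we have $\tau(t_1)=\tau_1$ at a time $t_1<\min(\epsilon,1/8)$ with $|\gamma|t_1\le1$. Since
\[
d\tau=A\omega^{-1}e^{-\gamma t}\rho(\vartheta)\,d\vartheta,
\]
Lemma \ref{L:profile} applies to $\vartheta$ as a function of $\tau$ when $\lambda$ is large. With $f$ from that lemma, define
\[
q=\frac{Ae^{-\gamma t}}{b\lambda\varrho}f(\tau(t),Y,X),\qquad X=\frac{x'}{\ell\varrho},\qquad Y=\lambda\Big(y+\frac{\dot\varrho}{2c\varrho}|x'|^2\Big),
\]
and
\[
\kappa=c^{-1}\big(\omega^2\varrho^{-4}-\ddot\varrho/\varrho\big).
\]
Note that $\kappa$ is $\omega^2$ times a fixed smooth periodic function of $\omega t$. The chain rule gives the lens identity
\[
\Big(\partial_t+\gamma+\frac c2\partial_y^{-1}\Delta_{x'}+\frac\kappa2|x'|^2\partial_y\Big)q=\frac{Ae^{-\gamma t}}{b\lambda\varrho}\big(\dot\tau\partial_\tau+\dot\vartheta\cH\big)f .
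\]
By the equation for $v$, we have $(\dot\tau\partial_\tau+\dot\vartheta\cH)f=-\dot\tau P^2(f\partial_Yf)$. Also $\|(1-P^2)\partial_Y(f^2)\|\lesssim\lambda^{-\delta}$. Hence, uniformly on $[0,t_1]$,
\begin{equation}\label{E:model}
\partial_tq+\frac c2\partial_y^{-1}\Delta_{x'}q+\frac\kappa2|x'|^2\partial_yq+bq\partial_yq+\gamma q=O_{L^2}(\lambda^{-r-\delta}).
\end{equation}

We record the size of $q$. We have $\|q\|\lesssim\lambda^{-r}$, $\|q\|_{L^\infty}\lesssim\lambda^{-1}$, and
\begin{equation}\label{E:qnorm}
\big\||\partial_y|^rq\big\|=b^{-1}A\ell_0e^{-\gamma t}\big\||\partial_Y|^rPv\big\| .
\end{equation}
The $L^2$ and $L^\infty$ bounds persist under up to twenty applications of $\lambda^{-1}\partial_y$ and $\ell\nabla_{x'}$. They persist with $\lessapprox$ if we also allow $\lambda\partial_y^{-1}$, $\omega^{-1}\partial_t$, and multiplication by $\lambda y$ or $x'/\ell$. This follows from the equation for $f$, from the identities
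\[
X_j=(X_j\partial_Y)\partial_Y^{-1},\qquad2Y=(S-X\cdot\nabla_X)\partial_Y^{-1},
\]
and from the fact that $\partial_Y^{-1}$ costs $\lambda^\delta$ on the range of $P$. In the same way,
\begin{equation}\label{E:weight}
\big\||x'/\ell|^n\partial_yq\big\|\lesssim\lambda^{n\delta}\lambda^{1-r}.
\end{equation}

\subsection{The waveguide}
Fix a cutoff $\chi_1(x)$ equal to $1$ for $|x|\le2$ and supported in $|x|<3$. We use it to pass from $\bR^3$ to $\bT^3$.

\begin{lemma}\label{L:guide}
For large $\lambda$ there is a smooth solution $\hat U=\psi+\hat e$ of \eqref{E:cons} on $[0,1/8]\times\bT^3$ such that:

\noindent(i) $\|\hat Z\|_j\lesssim_j d\mu^{j-1}$ for all real $j\ge2$, and $|\partial^j\psi|\lesssim_j d\mu^j$ for all integers $j\geq0$;

\noindent(ii) $|\hat U|\lesssim d$, $|\partial\hat U|\lesssim d\mu$, and $|\nabla^2\hat U|\lesssim\omega^2$;

\noindent(iii) $\hat e(0)=0$ and $\|\hat e\|_{L^2L^\infty}\lessapprox d^2\mu^{1/2}$;

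\noindent(iv) $|b\psi^1-\frac12\kappa(t)|x'|^2|\lesssim d(\mu|y|+|\mu x'|^n)+\lambda^{-10}$.
\end{lemma}

\begin{proof}
For $U^0=0$ and $\operatorname{div}\vec U=0$, the linearization of \eqref{E:cons} at $0$ is a damped wave equation with speed $\cs$ and damping rate $\gs=2\bar\varepsilon/(3\uplambda)$. It has the solutions
\[
e^{-\gs t}e^{\ii(\xi\cdot x-\Omega t)}\mathbf v,\qquad\mathbf v\perp\xi,\qquad\Omega(\xi)=(\cs^2|\xi|^2-\gs^2)^{1/2}.
\]
Let $|\xi'|\sim\mu$ and $|\varsigma|\lesssim\mu^{1/2}$. Since $\cs<c$, the equation $c\xi_1-\Omega(\xi)=\varsigma$ has a unique root $\xi_1=\xi_1(\varsigma,|\xi'|)$. This root is a symbol of size $\mu$, with $\partial\xi_1/\partial|\xi'|\sim1$.

Choose a real function $g$ on $\bR^2$ whose Fourier transform lies in $C_c^\infty(\{1<|\xi'|<2\})$, with $g=\frac12|x'|^2+O(|x'|^n)$. This is possible because only finitely many moments of $\hat g$ are prescribed. Let $K(t)=b^{-1}e^{\gs t}\kappa(t)\chi(8t)$. Then $\|\varsigma^j\hat K\|_{L^1}\lesssim\omega^{2+j}$, and $\omega$ is smaller than $\mu^{1/2}$ by a power of $\lambda$. Define
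\[
\Psi=\frac{e^{-\gs t}}{(2\pi)^3\mu^4}\iint e^{\ii(\varsigma t+\xi_1y+\xi'\cdot x')}\hat K(\varsigma)\,\chi\Big(\frac\varsigma{\sqrt\mu}\Big)\hat g\Big(\frac{\xi'}\mu\Big)\Big(1,-\frac{\xi_1\xi'}{|\xi'|^2}\Big)d\varsigma\,d\xi' .
\]
Then $(0,\operatorname{Re}\Psi)$ solves the linearized equation. On $y=0$ we have $b\Psi^1=\kappa\mu^{-2}g(\mu x')+O(\lambda^{-\infty})$ for $0\le t\le1/8$.

For fixed $\varsigma$, the second derivative of $\xi_1$ in the direction orthogonal to $\xi'$ is comparable to $1/\mu$. Van der Corput's lemma and Plancherel's theorem in $x'$ give
\begin{equation}\label{E:Psi}
|\partial^j\Psi|\lesssim d\mu^j\la\mu y\ra^{-1/2},\qquad\|\partial^j\Psi(t,y,\cdot)\|_{L^2_{x'}}\lesssim d\mu^{j-1}.
\end{equation}
Next, write $\hat K$ as an integral over $|t'|\le1/4$. The phase becomes $\xi\cdot x-c\xi_1t'-\Omega(\xi)(t-t')$, which is not stationary for $|x|\ge1$. So $\Psi$ and its derivatives are $O(\lambda^{-\infty})$ there.

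Put $\psi=\chi_1(0,\operatorname{Re}\Psi)$. Then (iv) and the pointwise bounds in (i) hold. The error that $\psi$ makes in \eqref{E:cons} has the form $\partial_\alpha\cF^\alpha$. Here $\cF$ consists of the nonlinear terms, which are $O(|\psi||\partial\psi|+|\psi|^2)$, and of the time integral of the negligible cutoff error. By \eqref{E:Psi},
\[
\|\cF(t)\|\lesssim d^2\mu^{-1/2}(\log\mu)^{1/2}.
\]

Let $\hat U$ be the solution with the same Cauchy data as $\psi$. As long as $|\partial\hat U|\le1$, Proposition \ref{P:energy} gives the Sobolev bounds in (i). Proposition \ref{P:diff} gives
\[
\|\hat e\|+\|\sT^0[\hat U]-\sT^0[\psi]\|_{H^{-1}}\lessapprox d^2\mu^{-1/2}.
\]
By the Sobolev bounds, frequencies above $\mu^{1+\delta}$ are negligible. For lower frequencies Bernstein's inequality gives
\[
|\nabla^j\hat e|\lessapprox d^2\mu^{j+1}\quad(j\le2),\qquad|\sT^0[\hat U]-\sT^0[\psi]|\lessapprox d^2\mu^2 .
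\]
By \eqref{E:small} and \eqref{E:first}, this proves (ii). Since $d\mu\to0$, the solution exists on $[0,1/8]$.

Finally, $\mu^{1+\delta}\|\hat U\|_{L^\infty}\le1$. So Corollary \ref{C:tat} applies at all frequencies up to $\mu^{1+\delta}$, with $U^\flat=0$ and with $1$ in place of $\omega$. Together with Proposition \ref{P:diff}, it gives (iii).
\end{proof}

\subsection{The approximate solution}
Tensor indices now refer to the coordinates $(t,y,x')$, and primes on $B$ and $F$ denote differentials at $U=0$. The matrix $p_0=B^{yy}(0)$ is \eqref{E:p} evaluated at $\tau=c$ and $\xi=(1,0,0)$. It is symmetric, and its kernel is spanned by $\bz=(z_0,1,0,0)$, where
\begin{equation}\label{E:ker}
(3a_1c^2+a_2)z_0=(a_1+a_2)c,\qquad(a_1+a_2)cz_0=a_2c^2+\tfrac{a_1-4}3 .
\end{equation}
Put
\[
\mathbf m_1=-(\partial_\tau p)\bz,\qquad\mathbf m_2=\upeta\big(a_2z_0-(a_1+a_2)c,\ \tfrac{a_1-4}3,\ 0,\ 0\big),\qquad m_0=\bz\cdot\mathbf m_1 .
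\]
Since $c$ is a simple root of $\det p$, we have $m_0\ne0$. We claim that
\begin{equation}\label{E:gamma}
\bz\cdot\mathbf m_2=\frac c2m_0,\qquad\bz\cdot B^{yy\prime}[U]\bz=m_0\,bU^1,\qquad\bz\cdot F^{y\prime}\bz=m_0\gamma .
\end{equation}
The last identity defines $\gamma$. In the first, both sides equal $\upeta(-3a_1c^2z_0^2+(a_1+a_2)cz_0-a_2c^2)$ by \eqref{E:ker}. For the second, \eqref{E:cones} shows that the fast root at $\xi=(1,0,0)$ is $\tau=c+bU^1+O(|U|^2)$. Differentiate $p\bz=0$ along this root and take the inner product with $\bz$.

Let $p_0^{-1}$ be the inverse of $p_0$ on $\bz^\perp$, extended by zero on $\bz$. Define
\begin{gather*}
H^\alpha=B^{\alpha y\prime}\big[\psi+\tfrac12\bz q\big]\bz q+F^{\alpha\prime}\bz\,\partial_y^{-1}q,\qquad
G=H^y+\mathbf m_1\partial_y^{-1}\partial_tq+\mathbf m_2\partial_y^{-2}\Delta_{x'}q,\\
\varphi_0=(z_0q,\ q,\ \partial_y^{-1}\nabla_{x'}q),\qquad\varphi_1=-p_0^{-1}G,\qquad\varphi=\chi_1(\varphi_0+\varphi_1),\qquad\tilde U=\hat U+\varphi .
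\end{gather*}

\begin{lemma}\label{L:res}
On $[0,t_1]$ we have $\partial_\alpha\sT^\alpha[\tilde U]=\partial_\alpha\cF^\alpha$, with
\[
\|\cF\|_{L^2L^2}+\|\cF^t(0)\|\lesssim\lambda^{-r-\delta}.
\]
\end{lemma}

\begin{proof}
Write $\equiv$ for equality modulo such divergences. Say that a term has \emph{size} $\mathsf s$ if its $L^2$ norm is $\lessapprox\mathsf s\lambda^{-r}$. Then $H^\alpha$, $G$, and $\varphi_1$ have size $d$, and $\varphi-\bz q$ has size $1/(\lambda\ell)$. A derivative in $t$ or $x'$ multiplies these sizes by at most $1/\ell$. By the weighted bounds for $q$, the terms caused by $\chi_1$ have size $\lambda^{-5}$. Their time integrals can be put into $\cF^t$, so we ignore them.

Taylor expansion gives
\[
\sT^\alpha[\tilde U]-\sT^\alpha[\hat U]=B^{\alpha\beta}(0)\partial_\beta\varphi+\partial_yH^\alpha+\text{errors}.
\]
The errors are the following.
\begin{itemize}
\item The term $(B(\tilde U)-B(\hat U))\partial\hat U$, and the term in $\partial_yH^\alpha$ containing $\partial_y\psi$, have size $\mu d$.
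\item The second-order remainder of $B$, multiplied by $\partial\varphi$, has size $\lambda d^2$.
\item The term $B'[\hat e]\partial\varphi$ vanishes at $t=0$. By Lemma \ref{L:guide}(iii), it has size $\lambda d^2\mu^{1/2}$ in $L^2_t$.
\item The terms in $B'[\psi+\varphi]\partial\varphi$ that contain $\varphi-\bz q$, or a derivative in $t$ or $x'$, have size $d/\ell$.
\item The term $F(\tilde U)-F(\hat U)-F'\bz q$ has size $d+1/(\lambda\ell)$.
\end{itemize}
By \eqref{E:small}, all of these can be put into $\cF$.

For $\alpha\ne y$ we have $\partial_\alpha\partial_yH^\alpha=\partial_y(\partial_\alpha H^\alpha)\equiv0$. In the same way, $B^{\alpha\beta}(0)\partial_\alpha\partial_\beta\varphi_1\equiv p_0\partial_y^2\varphi_1$.

The velocity part of $\varphi_0$ is the gradient $\nabla\partial_y^{-1}q$. Insert $\varphi_0$ into \eqref{E:p}, recalling that the time derivative at fixed $x$ is $\partial_t-c\partial_y$. The terms in $\partial_y^2q$ cancel by \eqref{E:ker}, and we obtain
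\[
B^{\alpha\beta}(0)\partial_\alpha\partial_\beta\varphi_0\equiv\mathbf m_1\partial_t\partial_yq+\mathbf m_2\Delta_{x'}q .
\]
The omitted terms are $y$-derivatives of terms of size $\omega^2/\lambda$ or $\omega/(\lambda\ell)$. Altogether,
\[
\partial_\alpha\sT^\alpha[\tilde U]\equiv\partial_y^2(G+p_0\varphi_1)=|\bz|^{-2}\bz\,\partial_y(\bz\cdot\partial_yG).
\]
By \eqref{E:gamma},
\[
\bz\cdot\partial_yG=m_0\Big(\partial_tq+\frac c2\partial_y^{-1}\Delta_{x'}q+b\,\partial_y(\psi^1q)+bq\partial_yq+\gamma q\Big).
\]
By Lemma \ref{L:guide}(iv) and \eqref{E:weight}, the difference $b\,\partial_y(\psi^1q)-\frac\kappa2|x'|^2\partial_yq$ has size $\mu d$, apart from a term of norm $O(d\lambda^{-n\delta}\lambda^{1-r})=O(\lambda^{-r-1})$. The lemma now follows from \eqref{E:model}.
\end{proof}

\subsection{Proof of Theorem \ref{T:ill}}
The bounds for $q$ and $\hat U$ give
\[
|\varphi|\lesssim\lambda^{-1},\qquad|\partial\tilde U|\lesssim1,\qquad\|\tilde U\|_{H^3}\lesssim\lambda^{3-r}.
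\]
Let $U$ be the solution with the same Cauchy data as $\tilde U$. Since $v_0$ belongs to every $\cX^N$, these data are smooth, and $\|Z(0)\|_j\lesssim_j\lambda^{j-r}$ for all $j\ge3$. The $H^r$ norm of the guide tends to zero by \eqref{E:guidesmall}. Derivatives of $q$ in $t$ and $x'$ are smaller than derivatives in $y$ by a power of $\lambda$. So \eqref{E:qnorm} shows that the norm of the data in Theorem \ref{T:ill} is at most
\begin{equation}\label{E:data}
C_0A\ell_0+o(1),
\end{equation}
where $C_0$ does not depend on $\tau_1,\rho,A,\ell_0$. Also $\|Z(0)\|_2\to0$.

We show that $U$ exists on $[0,t_1]$. Assume that on some initial subinterval
\begin{equation}\label{E:boot}
\|\partial U\|_{L^2L^\infty}\le M,\qquad\|U-\hat U\|_{L^2L^\infty}\le\lambda^{s-1},
\end{equation}
where $M$ is a large constant. By Proposition \ref{P:energy}, $\|U\|_{L^\infty}\to0$ and $\|Z\|_j\lesssim\lambda^{j-r}$ for all $j\ge3$. So the frequencies of $Z$ above $\lambda_1=\lambda^{1+\delta/4}$ are negligible, as are those of $\hat U$.

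Let $(e,E)$ be as in Proposition \ref{P:diff}. By Lemma \ref{L:res}, $\|(e,E)\|_0\lesssim\lambda^{-r-\delta}$. At frequencies $\nu\le\lambda_1$, Corollary \ref{C:tat} applies with $U^\flat=\hat U$, by Lemma \ref{L:guide}(ii) and \eqref{E:boot}. It gives
\[
\nu\|e_\nu\|_{L^2L^\infty}+\|E_\nu\|_{L^2L^\infty}\lesssim\nu^2\lambda^s(\log\lambda)^{1/2}\lambda^{-r-\delta}.
\]
Summing over $\nu\le\lambda_1$, we find
\[
\|P_{\le\lambda_1}(\nabla e,E)\|_{L^2L^\infty}\to0,\qquad\|P_{\le\lambda_1}e\|_{L^2L^\infty}\lesssim\lambda^{-1}.
\]
Bernstein's inequality gives $\|P_{\le\lambda_1}\cF^t\|_{L^2L^\infty}\to0$. It follows that $\|U-\hat U\|_{L^2L^\infty}\lesssim\lambda^{-1}$. By \eqref{E:first}, it also follows that $\|\partial U\|_{L^2L^\infty}\le C_1+o(1)$, where $C_1$ depends only on the Lipschitz bound for $\tilde U$. With $M=2C_1$, both bounds in \eqref{E:boot} improve strictly for large $\lambda$. Hence $U$ is smooth on $[0,t_1]$.

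Interpolating between $\|e\|\lesssim\lambda^{-r-\delta}$ and $\|e\|_{H^3}\lesssim\lambda^{3-r}$ gives $\|e\|_{H^r}\to0$. By \eqref{E:guidesmall}, \eqref{E:qnorm}, and Lemma \ref{L:profile},
\[
\|u^1(t_1)\|_{H^r}\ge C_2^{-1}A\ell_0\Big(\big\||\partial_Y|^rv_B(\tau_1)\big\|-C_2\Big)-o(1),
\]
where $C_2$ does not depend on $\tau_1,\rho,A,\ell_0$.

It remains to fix the parameters. By \eqref{E:blow}, we can choose $\tau_1$ so that the expression in parentheses exceeds $4C_0C_2\epsilon^{-2}$. Then we choose $\rho$ and $A$ as above, and put $\ell_0=\epsilon/(2C_0A)$. For large $\lambda$ the data have norm less than $\epsilon$ by \eqref{E:data}, while $\|u^1(t_1)\|_{H^r}>1/\epsilon$. \qed

\end{document}
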